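\documentclass[11pt]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{ThmA}{Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\op}{\operatorname}
\newcommand{\Bun}{\op{Bun}}\newcommand{\Loc}{\op{Loc}}
\newcommand{\Coh}{\op{Coh}}\newcommand{\IndCoh}{\op{IndCoh}}
\newcommand{\Dmod}{\op{Dmod}}\newcommand{\RHom}{\op{RHom}}
\newcommand{\sHom}{R\mathcal{H}om}\newcommand{\wt}{\op{wt}}
\newcommand{\C}{\mathbb C}\newcommand{\bD}{\mathbb D}\newcommand{\bL}{\mathbb L}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\fh}{\mathfrak h}\newcommand{\fP}{\mathfrak P}
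\newcommand{\LL}{\mathbf L}\newcommand{\ba}{\mathbf a}\newcommand{\bs}{\mathbf s}
\newcommand{\dR}{\mathrm{dR}}

\title[Duality of Hitchin fibrations over the whole base]{Duality of Hitchin Fibrations over the Whole Base: the Dolbeault Geometric Langlands Equivalence for Semisimple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Dolbeault geometric Langlands conjecture of Donagi and Pantev, in the form given by P\u adurariu and Toda, over the whole Hitchin base. The result holds for every semisimple group in genus at least three, and for groups without a factor of type $A_1$ in genus two. The kernel is a maximal Cohen--Macaulay extension of the Poincar\'e bundle. It follows that the quasi-BPS categories of Langlands dual groups are equivalent. The proof reduces the de Rham geometric Langlands equivalence modulo large primes.
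\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Dual Hitchin Fibrations}
Fix a smooth connected projective complex curve $C$ of genus $g\ge2$, with canonical bundle $\Omega$, and a semisimple group $G$ with Langlands dual $\hat G$. The stacks of Higgs bundles $X=T^*\Bun_G$ and $\hat X=T^*\Bun_{\hat G}$ map to a common Hitchin base $B$. Their components $X^\chi$ and $\hat X^w$ are indexed by $\chi\in\pi_1(G)=Z(\hat G)^\vee$ and $w\in\pi_1(\hat G)=Z(G)^\vee$. Donagi and Pantev \cite{DP} showed that the general fibres are dual to each other. They conjectured that the resulting Fourier--Mukai transform extends over all of $B$.

\subsection*{Singular Fibres}
The known equivalences for singular fibres are in type $A$. Arinkin \cite{Ari} treated integral spectral curves, and Melo--Rapagnetta--Viviani \cite{MRV} treated fine compactified Jacobians of reduced ones. For $(\op{SL}_n,\op{PGL}_n)$ see \cite{FHR,GS}. Ruan and Shu \cite{RS} used this transform to describe the mirrors of orbifold points over the elliptic locus, confirming predictions of Frenkel and Witten \cite{FW}. For other groups there are the partial transforms of Arinkin--Fedorov \cite{AF} and Li \cite{Li}.

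\subsection*{Limit Categories}
Outside the elliptic locus the fibres of $X$ are not quasi-compact, and the conjecture has to be corrected. P\u adurariu and Toda \cite{PT} keep the semistable locus $Y=\hat X^{ss}$ on one side. On the other side they define, by a bound on weights, the \emph{limit category} $\LL(X)\subset\Coh(X)$. Their Conjecture 1.1 is the ind-completion of an equivalence
\begin{equation}\label{conj}
\Coh(Y^w)_{-\chi}\simeq\LL(X^\chi)_w,
\end{equation}
where subscripts are central characters. Toda proved it for $\op{GL}_2$ over the locus of reduced spectral curves \cite{To1}, and in type $A$ over an open set larger than the elliptic locus \cite{To2}. Semiorthogonal decompositions of the two sides are constructed in \cite{PT,BPT,To3}.

\subsection*{Main Results}
Throughout the article, \emph{if $g=2$ we assume that $G$ has no simple factor of type $A_1$}. Let $\cP$ be the reflexive extension of the Poincar\'e bundle to $X\times_B\hat X$.

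\begin{ThmA}[Theorem \ref{CM}]\label{A}
The sheaf $\cP$ is maximal Cohen--Macaulay on $X\times_BY$. Along $X$ it satisfies the weight bound defining the limit category.
\end{ThmA}

The next theorem is our main result.

\begin{ThmA}[Theorem \ref{main}]\label{B}
The sheaf $\cP$ defines an $\cO(B)$-linear equivalence
$$\Phi:\Coh(Y)\xrightarrow{\ \sim\ }\LL(X),$$
given on perfect complexes by $\cF\mapsto\op{pr}_{X*}(\cP\otimes\op{pr}_Y^*\cF)$. It induces \eqref{conj} for all $\chi$ and $w$, and it matches the objects with nilpotent singular support.
\end{ThmA}

The limit categories of the semistable loci are the quasi-BPS categories, which play the role of non-commutative resolutions of the singular moduli spaces. They give a symmetric form of the duality, also conjectured in \cite{PT}.

\begin{ThmA}[Theorem \ref{bps}]\label{Cc}
There is an equivalence $\LL(\hat X^{w,ss})_{-\chi}\simeq\LL(X^{\chi,ss})_w$.
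\end{ThmA}

We also extend the fibrewise fractional Hecke eigenproperty of \cite{RS} to all polystable Higgs bundles (Corollary \ref{frac}). We do not prove the further expected compatibilities of $\Phi$ with parabolic induction, non-abelian Hecke functors and the Whittaker normalisation.

\subsection*{Organisation of the article and strategy of the proofs}
In characteristic $p$, D-modules on $\Bun_G$ are twisted sheaves on $X$, and the stack of local systems is a twisted form of $\hat X$. Bezrukavnikov--Braverman \cite{BB} and Chen--Zhu \cite{CZ2} used this to pass from the duality of general Hitchin fibres to a generic de Rham equivalence. We go in the opposite direction, starting from the de Rham equivalence over $\C$ proved in \cite{GLC}.

Section \ref{S2} contains preliminaries. In Section \ref{S3} we show that the de Rham equivalence has a coherent kernel. In Section \ref{S4} we identify its reduction with a twist of $\cP$ and prove Theorem \ref{A}. The limit category appears because the weights of a D-module coming from characteristic zero exceed those of $D$ itself by a bounded amount. After untwisting and dividing by $p$, this is exactly the bound of \cite{PT}. Section \ref{S5} transports full faithfulness. Section \ref{S6} proves a converse to the weight estimate: D-modules coming from characteristic zero detect every object of the limit category. Section \ref{S7} concludes.

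Deducing results in characteristic zero from quantisation modulo $p$ follows \cite{BK,BT}. Supports of reductions of holonomic modules are studied in \cite{Bit}. Lemma \ref{strata} is the method of Teleman \cite{Tel} and Halpern-Leistner \cite{HL}, and \S\ref{shift} is in the spirit of derived localisation \cite{MN}.

\subsection*{Notations}
Functors are derived, and $\Coh$ is the bounded derived category of coherent sheaves. We fix a maximal torus $T\subset G$, with Weyl group $W$, and a square root of $\Omega$. The sign conventions for the duality are permuted by the Chevalley involution and by negating Higgs fields on $\hat X$. We choose them so that the signs in Section \ref{S4} are positive.

\section{Preliminaries}\label{S2}

\subsection{Hitchin fibrations}
Put $n=(g-1)\dim G$. The stack $X$ is a classical local complete intersection of dimension $2n$, and the Hitchin map $h:X\to B$ is flat \cite[\S2]{BD}. The semistable locus has a good moduli space projective over $B$ \cite{Sim}. Let $B^\heartsuit$ be the generically regular semisimple locus. Let $\fP\to B$ be the smooth Picard stack of torsors under the regular centraliser. It acts on $X$, and the Hitchin section identifies it with an open substack.

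\begin{Lem}\label{codim}
\emph{(i)} The singular locus of $X$ has codimension at least $4$.

\emph{(ii)} Off a subset of codimension at least $2$ in $B$, the fibres of $X^\chi$ are geometrically integral.
\end{Lem}
\begin{proof}
For a simple factor with Coxeter number $d$, the closed cone $B\setminus B^\heartsuit$ meets $H^0(\Omega^d)$ only at $0$, since the Coxeter eigenvector is regular. Its codimension is therefore at least $(2d-1)(g-1)\ge5$.

A point of $X$ is singular exactly when its automorphism group is infinite. Over $B^\heartsuit$ this group lies in a torus, so a singular point comes from a maximal proper Levi subgroup $G_1$. Higgs bundles for $G_1$ form a classical stack of dimension $(2g-2)\dim G_1+1\le 2n-7$. This proves (i).

Over $B^\heartsuit$, the stack $\fP_b$ is dense in the complete intersection $X_b$. Moreover $\pi_0(\fP_b)=\pi_1(G)$ unless $b$ comes from a proper endoscopic group \cite[\S\S4.10, 4.16, 6.3]{Ngo}. (These facts do not depend on the degree of the twisting bundle.) If this group has $r$ fewer positive roots than $G$ and centre of dimension $z$, its base has codimension at least $2(g-1)r-z$. We have $r\ge\max(z,1)$, and $r\ge z+1$ in the absence of $A_1$ factors. This proves (ii).
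\end{proof}

By (i) and \cite[XI, 3.14]{SGA2}, every scheme smooth over $X$ or $\hat X$ is locally factorial. By (ii), the complete intersection $X\times_B\hat X$ is normal.

Call a rational coweight $\theta$ \emph{deep} if $\langle\theta,\alpha_i\rangle\ge\deg\Omega$ for all simple roots. All our $\theta$ will be deep. Let $U_\theta\subset\Bun_G$ consist of the bundles of Harder--Narasimhan (HN) type $\le\theta$, and put $X_\theta=T^*U_\theta$.

\begin{Lem}\label{deep}
$X_\theta$ is the union of the HN strata of Higgs bundles of type $\le\theta$.
\end{Lem}
\begin{proof}
The type of $(E,\varphi)$ is at most the type $\nu$ of $E$. Suppose $\nu\not\le\theta$. Expand $\nu-\theta$ in simple coroots and take its scalar product with its positive part. This gives an index $i$ with positive coefficient and $\langle\nu-\theta,\alpha_i\rangle>0$. The HN reduction induces a reduction to the $i$-th maximal parabolic $Q$, for which all slopes of $\mathfrak g/\mathfrak q$ are less than $-\deg\Omega$. So $\varphi$ preserves it, and the type of $(E,\varphi)$ is not $\le\theta$.
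\end{proof}

\subsection{The Poincar\'e sheaf}
Let $b\in B$ be regular semisimple at $c\in C$, let $\tau\in\mathfrak t^*\otimes\Omega_c$ lift $b(c)$, and let $\mu\in X_*(T)$. Near $c$, a Higgs bundle in $X_b$ reduces to $T$. Modifying this $T$-bundle by $\mu$ is the action of an element $t_{\mu,\tau}\in\fP_b$. Likewise the fibre at $c$ of a point of $\hat X_b$ reduces to $\hat T$, and $\mu$ defines a line bundle $\cL_{\mu,\tau}$ on $\hat X_b$.

\begin{Thm}[{\cite{DP}, \cite[\S3]{CZ2}}]\label{DP}
Over a dense open subset of $B$ we have $X=\fP$ and $\hat X=\hat\fP$, and a bimultiplicative line bundle on $X\times_B\hat X$ makes these Picard stacks dual. Its restriction to $\{t_{\mu,\tau}\}\times\hat X_b$ is $\cL_{\mu,\tau}$. The $t_{\mu,\tau}$, with $c$ in any dense open subset, generate $\fP_b$. The construction is symmetric in $G$ and $\hat G$ and invariant under dilation of Higgs fields.
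\end{Thm}

Let $\tilde B\to B$ be \'etale. By Lemma \ref{codim}(ii), the vertical divisors of $(X^\chi\times_B\hat X^w)_{\tilde B}$ come from $\tilde B$. Hence
\begin{equation}\label{unique}
\text{a reflexive sheaf of rank one is determined by its generic fibre, up to }\op{Pic}\tilde B.
\end{equation}
In particular the Poincar\'e bundle has a unique reflexive extension $\cP$ up to isomorphism, and $\cP$ is invariant under dilation. On $X^\chi\times_B\hat X^w$ the two centres act on it by $w$ and $\chi$.

For a section $t$ of $\fP$ over $\tilde B$, extend the generic fibre of $\cP|_{t\times\hat X}$ to a line bundle $\cL_t$ on $\hat X_{\tilde B}$, using factoriality. By \eqref{unique}, locally on $\tilde B$,
\begin{equation}\label{transl}
(t\times\op{id})^*\cP\cong\cP\otimes\cL_t.
\end{equation}

\subsection{Limit categories}\label{limit}
Write a quasi-compact open $U\subset\Bun_G$ as $Z/H$, with $Z$ smooth and quasi-projective and $H$ a general linear group. Then $T^*U=\mathsf X/H$, where $\mathsf X\subset T^*Z$ is the complete intersection cut out by the moment map. Let $\lambda:\mathbb G_m\to H$ fix $x\in\mathsf X$. Let $\eta$ be the sum of the positive weights of $\lambda$ on $T_x(T^*Z)$.

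For a complex $N$ on $T^*U$, we always write $N_x$ for the derived fibre at $x$ of its \emph{direct image to $T^*Z$}. Put
$$e(N;x,\lambda)=(\text{largest weight of }N_x)-\eta/2.$$
The limit category of an open substack of $T^*U$ consists of the bounded coherent complexes with $e(N;x,\lambda)\le0$ for all $(x,\lambda)$.

The equations indexed by $\fh/\fh_x$ are transverse at $x$, and contribute a factor $\bigwedge(\fh/\fh_x)$ to $N_x$. Removing it expresses $e$ through a minimal presentation at $x$. This gives the intrinsic definition of \cite{PT}, and shows that $e$ is invariant under automorphisms of $X_{\tilde B}$. We need the following result.

\begin{Thm}[{\cite{PT}; see also \cite{To3}}]\label{PT}
For an inclusion $j$ of quasi-compact open unions of HN strata of $X$, the restriction functor between limit categories has a fully faithful left adjoint $j_!$. The category $\lim_\theta\op{Ind}\LL(X_\theta)$ is compactly generated. Its category $\LL(X)$ of compact objects is the union of the $j_!\LL(X_\theta)$.
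\end{Thm}

\subsection{Reduction modulo $p$}
Any finite collection of our objects is defined over a smooth finitely generated subring $R\subset\C$. A statement holds \emph{for almost all $p$} if, after enlarging $R$, it holds over the algebraic closure of every finite residue field. A subscript $p$ denotes this reduction. We use two facts repeatedly.

First, generic freeness holds for finite modules over a filtered $R$-algebra whose associated graded algebra is commutative and finitely generated. So if a bounded below complex has finitely generated cohomology modules, then its cohomology in any fixed range of degrees commutes with reduction for almost all $p$.

Second, let a split reductive group act on a finitely generated commutative $R$-algebra and compatibly on a finite module. Then the invariants are finitely generated, and the higher cohomology vanishes after inverting an integer \cite[Theorem 33]{FvdK}. (For the module, apply the theorem to the square-zero extension.) This extends to the filtered setting by taking associated graded objects.

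\subsection{Cohomology along the strata}
Let $\Sigma$ be a HN stratum which is closed in an open substack of $T^*U$. It is a $\Theta$-stratum \cite{HL}. Thus there are a cocharacter $\lambda$, with parabolic $Q\subset H$, and an open subset $S^0\subset\mathsf X^\lambda$, called the centre, such that $\Sigma$ is the quotient by $Q$ of the attractor of $S^0$. Stabilisers of points of the attractor lie in $Q$. Let $\rho$ be the sum of the positive weights of $\lambda$ on $\fh$. These data spread out over $R$.

\begin{Lem}\label{strata}
Let $\cH$ be a bounded below complex with coherent cohomology.

\emph{(i)} If the weights of $\cH_x$ are less than $\eta-\rho$ for all $x\in S^0$, then $R\Gamma_\Sigma(\cH)=0$.

\emph{(ii)} If $\cH$ is a sheaf, each $H^i_\Sigma(\cH)$ has a finite filtration by subquotients of cohomology groups of coherent sheaves on the quotient of $S^0$ by the Levi subgroup of $Q$.
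\end{Lem}
\begin{proof}
Choose an open $V^0\subset(T^*Z)^\lambda$, stable under the Levi subgroup, which meets $\mathsf X$ in $S^0$ and on which infinitesimal stabilisers lie in $\mathfrak q$. Let $V^+$ be its attractor. The map $H\times^QV^+\to T^*Z$ is unramified, with normal bundle $\mathcal N$, and over $\mathsf X$ it is the inclusion of the stratum. Filtering by pole order, $R\Gamma_\Sigma(\cH)$ has graded pieces
$$R\Gamma(V^+/Q,\ \cH|_{V^+}\otimes\det\mathcal N\otimes\op{Sym}^j\mathcal N)[-\op{rk}\mathcal N],\qquad j\ge0.$$
The weights of $\mathcal N$ are negative, with sum $\rho-\eta$. Functions on $V^+$ and on the unipotent radical of $Q$ have weights $\le0$, with finite weight spaces over $V^0$. By the graded Nakayama lemma, applied one coordinate at a time, the weights of $\cH|_{V^+}$ are bounded above by those of the $\cH_x$. Only weight zero contributes to the cohomology of $Q$. Both assertions follow.
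\end{proof}

Let $\Loc$ be the stack of de Rham $\hat G$-local systems. It is a classical local complete intersection of dimension $2n$ \cite[\S2.11]{BD}, with a quasi-projective good moduli space $\pi:\Loc\to M$.

The graded ring $\Lambda=\op{Sym}(\fh^*[-2])^H$ acts on $\Coh(X_\theta)$ by cohomological operators. There are similar rings for $Y$ and $\Loc$. For $\Loc$ one uses its presentation as the zero locus of a residue \cite[\S\S10--11]{AG}. Singular supports lie in the stack $\op{Sing}$ of pairs $(x,\xi)$ with $\xi$ an infinitesimal automorphism of $x$. The ideal $\Lambda_+$ cuts out the locus where $\xi$ is nilpotent. So the iterated cone of generators of $\Lambda_+$ on any object has nilpotent singular support.

\begin{Lem}\label{finite}
Let $S$ be affine of finite type and $\cG\in\Coh(X_\theta\times S)$.

\emph{(i)} Over $R$, each $H^i(X_\theta\times S,\cG)$ is finite over $\cO(B\times S)$, after enlarging $R$.

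\emph{(ii)} Over $\C$, for $N\in\Coh(X_\theta)$, the module $\bigoplus_i\op{Ext}^i(N\boxtimes\cO_S,\cG)$ is finite over $\cO(B\times S)\otimes\Lambda$.

\emph{(iii)} On $X_\theta$, $Y$ or $\Loc$ over $\C$, an object $A\in\Coh$ has nilpotent singular support if and only if $\RHom(A,A)$ is bounded. In that case $\RHom(N,A)$ is bounded for every $N\in\Coh$.
\end{Lem}
\begin{proof}
The semistable locus and the centres of the strata are stacks of semistable Higgs bundles for Levi subgroups. They have moduli spaces projective over $B$. So (i) follows from Lemmas \ref{deep} and \ref{strata}(ii).

The sum of the local Ext sheaves is coherent on $\op{Sing}$ \cite{Gul}. The strata pull back to $\Theta$-strata of $\op{Sing}\subset(T^*Z\times\fh)/H$, since automorphisms preserve HN reductions. The moduli spaces of their centres are finite over the previous ones times $\op{Spec}\Lambda$, since a nilpotent $\xi$ can be degenerated to zero. So the same argument gives (ii), and also its analogues on $Y$ and $\Loc$ locally over the moduli spaces. Now (iii) follows, because a finite graded $\Lambda$-module is bounded exactly when $\Lambda_+$ acts nilpotently.
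\end{proof}

\section{The de Rham Kernel}\label{S3}

\subsection{Review of the geometric Langlands theorem}
Let $\Psi:\IndCoh(\Loc)\to\op{QCoh}(\Loc)$ be the usual functor and $\Xi$ its left adjoint. Let $\Pi$ be right adjoint to the inclusion of $\IndCoh_{\rm Nilp}(\Loc)$. We use the following results.
\begin{itemize}
\item[(L1)] \cite{GLC} There is a $\op{QCoh}(\Loc)$-linear equivalence $\bL:\Dmod(\Bun_G)\simeq\IndCoh_{\rm Nilp}(\Loc)$. It takes Hecke functors over $C$ to tensor products with universal local systems, and $R\Gamma\circ\bL$ is the Whittaker coefficient up to shift. We have removed the half twist using $\Omega^{1/2}$. This alters the Hecke functors at most by rank one local systems of finite order.
\item[(L2)] \cite{AGKRRV}, \cite[I, \S2.3]{GLC} A D-module $N$ has nilpotent characteristic variety if and only if $\bL N$ is a direct sum of objects supported on closed fibres of $\pi$.
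\item[(L3)] \cite[Theorems D and E and the discussion following them]{FR} On such D-modules, $\Psi\bL$ is t-exact up to a shift. If $N$ is also constructible, the Euler characteristic of its Whittaker coefficient is, up to sign, the multiplicity in its characteristic cycle of the component of $h^{-1}(0)$ meeting the Hitchin section.
\item[(L4)] \cite{DG} The restriction to $U_\theta$ has a fully faithful left adjoint $j_!$. Every compact object of $\Dmod(\Bun_G)$ lies in its image for large $\theta$.
\end{itemize}

Over any base, a D-module on $U=Z/H$ will mean a strongly equivariant module over the crystalline differential operators $D_Z$. For a vector bundle $F$ on $U$, let $I(F)=(D_Z\otimes F)/\fh$ be the induced module. Since the moment map is flat, it is resolved by $D_Z\otimes F\otimes\bigwedge^\bullet\fh$. Hence $\op{gr}I(F)=F\otimes\cO_{T^*U}$ and $\RHom(I(F),N)=R\Gamma(U,F^\vee\otimes N)$.

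Over $\C$ the $I(F)$ are compact, they generate the connective part of $\Dmod(U)$, and Verdier duality permutes them up to a fixed shift \cite{DG}. We write $\bD$ for both Verdier and Serre duality.

\subsection{Coherence}
Put $U=U_\theta$. Let $K\in\Dmod(U)\otimes\IndCoh(\Loc)$ be the kernel of $j^*\bL^{-1}\Pi$. For $N$ compact and $\cF$ coherent,
\begin{equation}\label{kernel}
\RHom(N\boxtimes\cF,K)=\RHom(\bL j_!N,\bD\cF).
\end{equation}

\begin{Lem}\label{uniform}
There are finitely many compact objects of $\Dmod(U)$ such that every $I(F)$ is a retract of a finite extension of direct sums of them, with no shifts allowed.
\end{Lem}
\begin{proof}
The unit of Verdier duality is $u=\Delta_*\omega_U$, a bounded holonomic complex on $U\times U$. Choose $u_m\to u$ with cone in degrees $\le-m$, where $u_m$ is a finite complex of modules $I(F_1)\boxtimes I(F_2)$. Apply $\RHom(I(F),-)$ in the first variable. This functor has amplitude bounded independently of $F$. We obtain a map to $\bD I(F)$ whose cone lies in degrees $\le-m+O(1)$. For one large $m$, independent of $F$, there is no nonzero map from $\bD I(F)$ to this cone. So the map splits.
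\end{proof}

\begin{Prop}
$K$ is a bounded complex of coherent $D_U\boxtimes\cO_{\Loc}$-modules.
\end{Prop}
\begin{proof}
Let $A$ be the continuous extension of $\bD\bL j_!\bD$ from compact objects, so that $K=(\op{id}\otimes A)u$. By Lemma \ref{uniform}, the $A(I(F))$ lie in a fixed range of degrees. Then \eqref{kernel}, applied to the objects $I(F)\boxtimes\cF$ with $\cF$ a sheaf, shows that $K$ is bounded below. Also $\op{id}\otimes A$ is right t-exact up to shift. So $K$ agrees in degrees $>-m+O(1)$ with the bounded coherent complex $(\op{id}\otimes A)u_m$.
\end{proof}

Define contravariant functors $\bs^{\dR}(N)=\RHom_U(N,K)$, towards the spectral side, and $\ba^{\dR}(\cF)=\RHom_{\Loc}(\cF,K)$, towards the automorphic side. Both $\RHom(\cF,\bs^{\dR}N)$ and $\RHom(N,\ba^{\dR}\cF)$ equal $\RHom(N\boxtimes\cF,K)$. We have $\ba^{\dR}=j^*\bL^{-1}\Pi\bD$, and $\bs^{\dR}=\bD\bL j_!$ on compact objects.

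\begin{Prop}\label{dR}
Let $\cF\in\Coh(\Loc)$.

\emph{(i)} $\ba^{\dR}\cF$ is bounded and coherent.

\emph{(ii)} For all large $\theta$, the unit $\cF\to\bs^{\dR}\ba^{\dR}\cF$ is an isomorphism.

\emph{(iii)} Every compact object of $\Dmod(U)$ is of the form $\ba^{\dR}\cF$.
\end{Prop}
\begin{proof}
If $\cF$ has nilpotent singular support, then (i) and (ii) follow from (L1) and (L4). For (iii), take $\cF=\bs^{\dR}N$.

In general, approximating $\cF$ by perfect complexes shows that $\ba^{\dR}\cF$ is bounded below with coherent cohomology. For compact $N$, the complex $\RHom(\cF,\bs^{\dR}N)$ is bounded by Lemma \ref{finite}(iii). By Lemma \ref{uniform} the bound is uniform for $N=I(F)$, which gives (i).

The cone of the unit is an exact functor of $\cF$ with bounded below values. If it kills the cone of a map $\cF\to\cF[d]$ with $d>0$, then its value on $\cF$ is periodic, hence zero. Applying this to generators of $\Lambda_+$ gives (ii).
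\end{proof}

\subsection{Exactness}
On a smooth affine chart $S\to\Loc$, put
$$K^\vee=\sHom_{D_Z\boxtimes\cO_S}(K,D_Z\boxtimes\cO_S)[\dim Z].$$

\begin{Prop}\label{exact}
After a shift of $K$, both $K$ and $K^\vee$ lie in degrees $\le0$.
\end{Prop}
\begin{proof}
Let $\sigma:\op{Spec}\C\to\Loc$. Then $\sigma^*K[-2n]$ and $\sigma^!K$ are the restrictions to $U$ of $A^*=\bL^{-1}\Xi\sigma_*\C$ and $A^!=\bL^{-1}\Pi\sigma_*\C$. These have nilpotent characteristic variety by (L2). For any $N$,
$$\RHom(A^*,N)=\RHom(\sigma_*\C,\Psi\bL N),\qquad \RHom(N,A^!)=\RHom(\Psi\bL N,\sigma_*\C).$$
By (L3), there is an integer $d$, independent of $\sigma$, such that $A^*$ lies in degrees $\le d$ and $A^!$ in degrees $\ge d$. Shift $K$ so that $\sigma^*K$ lies in degrees $\le0$ and $\sigma^!K[2n]$ in degrees $\ge0$. Since $\Loc$ is Gorenstein, $\sigma^*K^\vee$ is dual to the holonomic complex $\sigma^!K[2n]$. So it also lies in degrees $\le0$.

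By generic freeness, a coherent $D_Z\boxtimes\cO_S$-module whose fibres at all closed points of $S$ vanish is zero. Apply this to the top cohomology of $K$ and of $K^\vee$.
\end{proof}

We keep this shift from now on. It does not affect Proposition \ref{dR}.

\section{Poincar\'e Sheaves in Characteristic $p$}\label{S4}

\subsection{D-modules and local systems}\label{charp}
In characteristic $p$, the ring $D_Z$ is an Azumaya algebra on the Frobenius twist of $T^*Z$ \cite{BB}. On a strongly equivariant module, $\xi^p-\xi^{[p]}$ acts by zero for $\xi\in\fh$. So D-modules on $U$ are twisted sheaves on the Frobenius twist of $T^*U$. We transport all Dolbeault objects along the Frobenius of the ground field, and omit the twist from the notation.

The \emph{rank} of a twisted sheaf is its rank over the centre divided by $p^{\dim Z}$. A \emph{splitting module} $\cS$ is a twisted vector bundle of rank one. Then $N\mapsto\cS\otimes N$ identifies sheaves with D-modules. Here $H$ acts on $N$ through Frobenius, which multiplies weights by $p$.

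Let $N$ be a D-module with a good filtration. Its Rees module is a flat family over $\mathbb A^1$ of coherent sheaves on $T^*Z$. The general members are the dilates of $N$, and the special member is the Frobenius direct image of $\op{gr}N$. Therefore
\begin{equation}\label{rees}
\text{the characteristic variety is the limit of the support under dilation.}
\end{equation}
If the support has dimension $\dim Z$, the same holds for cycles, with ranks as multiplicities.

Let $(x,\lambda)$ be as in \S\ref{limit}. The matrix algebra $D_x$ has a basis of monomials in coordinates and derivations with exponents less than $p$. So its extreme weights are $\pm(p-1)\eta$. The extreme weights of $\cS_x$ are $m(x,\lambda)\pm(p-1)\eta/2$, where $m(x,\lambda)$ is the mean weight of $\cS_x$. Thus the largest weight of $(\cS\otimes N)_x$ is
\begin{equation}\label{top}
(p-1)\eta+\eta/2+m(x,\lambda)+p\,e(N;x,\lambda).
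\end{equation}

\begin{Lem}\label{weights}
For fixed $\theta$ and $\lambda$, the weights of $(K_p)_x$ are at most $(p-1)\eta+O(1)$ for almost all $p$. Here and below, $O(1)$ is independent of $p$.
\end{Lem}
\begin{proof}
On a chart $S$ of $\Loc$, resolve $K$ over $R$ by weakly equivariant modules $(D_Z\otimes F)\boxtimes\cO_S$. Since $T^*Z$ is smooth, a bounded number of terms computes $(K_p)_x$. Their fibres have the weights of $D_x\otimes F_x$.
\end{proof}

For almost all $p$, the reduction $\Loc_p$ is the stack of semistable connections. The $p$-curvature gives a map $h_p:\Loc_p\to B$.

\begin{Thm}[\cite{CZ1,HZ}]\label{NAH}
There is an affine \'etale neighbourhood $(\tilde B,\tilde0)$ of $0\in B_p$ over which $\Loc_p$ and $Y_p$ are isomorphic. The same holds near every other point of $B_p$. The flat bundle and its $p$-curvature are obtained from the Frobenius pullback of the Higgs bundle by twisting with a torsor under the regular centraliser on $C\times\tilde B$.
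\end{Thm}

Fix $c_0\in C$. For a representation $V$ of $\hat G$, let $V_{c_0}$ be the associated tautological bundle on $Y$ or $\Loc$. Refining $\tilde B$, we trivialise the torsor at $c_0$, so that the two bundles $V_{c_0}$ correspond. For the same reason, on geometric fibres $\cL_{\mu,\tau}$ corresponds to an eigenline of the $p$-curvature.

\subsection{The Hecke relation}
\begin{Prop}\label{hecke}
For almost all $p$, the complex $K_p$ is a maximal Cohen--Macaulay twisted sheaf of rank one on $X_\theta\times_B\Loc_p$. For general $b$ and $c$, for $x\in X_b$, and for $\mu$ in a fixed finite generating set of $X_*(T)$,
\begin{equation}\label{eigen}
K_p|_{t_{\mu,\tau}x\times\Loc_b}\cong K_p|_{x\times\Loc_b}\otimes\cL_{\mu,\tau}.
\end{equation}
\end{Prop}
\begin{proof}
Let $\mu$ run through a finite set of dominant generators of $X_*(T)$ containing multiples $\mu_i$ of the fundamental coweights and their sum. Choose a projective resolution of the Schubert variety of $\mu$ which is an isomorphism over the open orbit, and is equivariant for $G[[z]]$ and for changes of coordinate. It gives a Hecke stack with a smooth map $r$ to $\Bun_G$ and a smooth projective map $q$ to $\Bun_G\times C$.

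By (L1) and the decomposition theorem, $q_*r^*K$ is a sum of shifts of the $K\otimes V_{\mu'}$ with $\mu'\le\mu$, in which $V_\mu$ occurs once. Here $V_{\mu'}$ denotes the universal local system of that highest weight. This isomorphism of coherent complexes survives reduction. The local systems of finite order in (L1) have zero $p$-curvature and play no role.

Modulo $p$, the functor $q_*r^*$ is pullback and pushforward of twisted sheaves along the cotangent correspondence $\Gamma\to X\times X\times T^*C$, up to an invertible bimodule \cite[\S3]{BB}. A point of $\Gamma$ gives two Higgs bundles $x',x$ that agree off $c$, and a covector $\zeta\in T_c^*C$. To find $\zeta$, write the modification as $(z-c)^{\mu'}$ in a local trivialisation and differentiate in $c$. The Higgs field at $c$ lies in the parabolic of $\mu'$, and we obtain
\begin{equation}\label{zeta}
\zeta=\langle\mu',\tau\rangle,\qquad \mu'\text{ a weight of }V_\mu,\quad\tau\text{ a lift of }h(x)(c).
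\end{equation}
Suppose $\tau$ is general, so that it satisfies no linear relation with integer coefficients of bounded size. Then there is just one point of $\Gamma$ over $(x,\langle\mu,\tau\rangle)$, namely $x'=t_{\mu,\tau}x$. The map $\Gamma\to X\times C$ is \'etale there, since the Higgs field acts invertibly on the tangent space of the open orbit. We call this branch of $\Gamma$ an \emph{extremal sheet}.

\emph{Step 1: $K_p$ is Cohen--Macaulay.} Let $(x,\sigma)\in\op{Supp}K_p$. By \eqref{zeta}, the eigenvalues of the $p$-curvature of $\sigma$ on $V_\mu$ are among the $\langle\mu',\tau\rangle$. So $h(x)$ determines $h_p(\sigma)$ up to finitely many choices. Both Hitchin maps are flat. Hence the support has codimension at least $n$ in $X\times\Loc_p$, that is, at least $\dim Z$ in the Gorenstein scheme $T^*Z\times S$.

By Proposition \ref{exact}, both $K_p$ and $K_p^\vee$ lie in degrees $\le0$. By the codimension bound and duality, both also lie in degrees $\ge0$. So $K_p$ is a Cohen--Macaulay sheaf of codimension exactly $\dim Z$. Each component of its support therefore dominates $B$ via $h$.

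\emph{Step 2: the support.} Take $(x,\sigma)$ in the support with $h(x)$ general, and let $\tau'$ lift $h_p(\sigma)(c)$. For each weight $\mu'$ of $V_\mu$ there is a unique weight $\gamma\mu'$ of $V_\mu$ with $\langle\mu',\tau'\rangle=\langle\gamma\mu',\tau\rangle$. As $\tau$ is general, $\gamma$ is the restriction of a single linear map.

The extremal sheets issuing from $x$ lie in the support of $q_*r^*K_p$. So $W\mu$ is contained in the image of the weights. Thus $\gamma$ maps each weight polytope onto itself. It is therefore invertible and permutes each $W\mu$. Changing $\tau'$ by $W$, we may assume that $\gamma$ fixes $\sum\mu_i$. Since $\gamma\mu_i\le\mu_i$ for every $i$, we get $\gamma=1$. Hence $h_p(\sigma)=h(x)$.

\emph{Step 3: the rank.} Localise the Hecke isomorphism along an extremal sheet and take the fibre at $c$. Near $X_b\times\Loc_b$, this identifies $t_{\mu,\tau}^*K_p$ with $K_p\otimes\cL_{\mu,\tau}$, up to an invertible twist from $X$. So the generic multiplicity $k$ of $K_p$ along $X^\chi\times_B\Loc_p^w$ does not depend on $\chi$.

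By \eqref{rees} and flatness of $h$, the characteristic cycle of $\sigma^*K_p$ is $k[h^{-1}(0)]$ for general $\sigma$. By generic freeness of $\op{gr}K$, the same holds over $\C$. There the Whittaker coefficient of $\bL^{-1}\Xi\sigma_*\C$ is one-dimensional, so $k=1$ by (L3). Since $K_p$ has no embedded components, it is scheme-theoretically supported on the fibre product. The localised Hecke isomorphism now gives \eqref{eigen}.
\end{proof}

\subsection{Untwisting}
We label the components of $\Loc_p$ by those of $Y_p$, using Theorem \ref{NAH}.

\begin{Prop}\label{untwist}
For almost all $p$ there is a line bundle $\cT$ on $\Loc_p$ with the following properties.

\emph{(i)} After shrinking $\tilde B$, for each $(\chi,w)$ there is a splitting module $\cS=\cS^{\chi,w}$ on $(X^\chi_\theta)_{\tilde B}$ such that
$$K_p\cong\cS\otimes\cP_p\otimes\cT\quad\text{on }(X_\theta^\chi\times_BY^w)_{\tilde B}.$$

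\emph{(ii)} Up to a line bundle from $M_p$, the bundle $\cT$ is the reduction of a member of a fixed finite set of line bundles on $\Loc$.
\end{Prop}
\begin{proof}
(i) The Hitchin section lies in a cotangent fibre, where $D$ is split by a delta module. Restrict $K_p$ to it over the generic point of $B$, and extend the result to a line bundle $\cT$ on the locally factorial stack $\Loc_p$.

Let $b$ be a geometric generic point. By \eqref{eigen} and Theorem \ref{DP}, the class of $(K_p\otimes\cP_p^{-1})|_{x\times Y_b}$ is unchanged when $x$ is translated by generators of $\fP_b$. So it equals $\cT$ for every $x$. By the seesaw principle, on the generic fibre of each component $K_p\otimes(\cP_p\otimes\cT)^{-1}$ is pulled back from a splitting module on $X^\chi$. Take a reflexive extension $\cS$ of this module. It is locally free by factoriality. Now apply \eqref{unique}.

(ii) The locus $H^0(\op{ad}E)\ne0$ in $\hat X$ contains no divisor. Indeed, such a divisor would be conical, so by factoriality it would locally have a homogeneous equation. As it does not dominate $\Bun_{\hat G}$, the equation would have degree zero. It would then be the full preimage of a divisor of $\Bun_{\hat G}$, with fibres of dimension greater than $n$. This is impossible.

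The nonempty fibres of $\Loc\to\Bun_{\hat G}$ are torsors under those of $\hat X$. So, off codimension two, $\Loc$ is an affine bundle over an open substack of $\Bun_{\hat G}$, and the same holds for $\Loc_p$. Thus $\cT$ comes from $\Bun_{\hat G}$.

By \cite{BH}, the Picard group of each component of $\Bun_{\hat G}$ is unchanged by reduction at large $p$, and the determinant bundles of the simple factors generate a subgroup of finite index. Their weights on $\Loc$ vanish, because flat Levi reductions have degree zero. So a fixed power of each descends to $M$.
\end{proof}

\subsection{Weights}
For $b\in B_p$, consider the component through $(0,\tilde0)$ of the preimage in $\mathbb A^1\times\tilde B$ of the curve $s\mapsto s\cdot b$. Call the points of $\tilde B$ on these curves \emph{accessible}. Every point of $B_p$ has a dilate, by a nonzero scalar, that lifts to an accessible point.

\begin{Lem}\label{centre}
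Let $\theta$ be large and fix $\lambda$. For almost all $p$, we have $m(x,\lambda)=O(1)$ at all $\lambda$-fixed points $x$ lying over accessible points.
\end{Lem}
\begin{proof}
The mean weight is locally constant on the fixed locus. So we may dilate $x$ to the zero section over $\tilde0$. There $\cS$ is the Frobenius pullback of a line bundle $\delta$ on $U_\theta^\chi$, by Cartier descent. Put $\epsilon=\delta^2\otimes\det T^*Z$. We obtain
$$m(x,\lambda)=p\wt_\lambda\delta+\tfrac{p-1}2\wt_\lambda\det T^*Z=\tfrac p2\wt_\lambda\epsilon_x+O(1).$$
Fix a pair $(x,\lambda)$ over $\C$, and dilate its reduction to lie over an accessible point. Lemma \ref{weights}, Proposition \ref{untwist} and \eqref{top} give $p(2e(\cP;x,\lambda)+\wt_\lambda\epsilon_x)\le O(1)$. Here $\cP_x$ is regarded as a complex on $Y^w$. The bracket is an integer, so for almost all $p$,
\begin{equation}\label{ineq}
2e(\cP;x,\lambda)+\wt_\lambda\epsilon_x\le0.
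\end{equation}

It remains to show that $\epsilon$, which may depend on $p$, is torsion. In rational Picard groups write $\epsilon=\sum n_i\mathcal D_i$, where the $\mathcal D_i$ are the determinant bundles of the simple factors. The denominators of the $n_i$ are bounded in terms of $G$ \cite{BH}.

Choose $x_0\in X^\chi$ induced from a $T$-Higgs bundle and lying over $B^\heartsuit$. Let $\lambda$ be a coroot of the $i$-th factor, and put $x_k=t_{\lambda,\tau}^kx_0$. By \eqref{transl}, the numbers $e(\cP;x_k,\pm\lambda)$ do not depend on $k$. So \eqref{ineq}, applied to $\pm\lambda$, bounds $|\wt_\lambda\epsilon_{x_k}|$ independently of $k$ and $\theta$, whenever $x_k\in X_\theta$. On the other hand,
$$\wt_\lambda\epsilon_{x_k}-\wt_\lambda\epsilon_{x_0}=\pm k\,n_i\,(\lambda,\lambda),$$
where $(\ ,\ )$ is the Killing form. Choose $k$ large, and then $\theta$ with $x_0,x_k\in X_\theta$. This forces $n_i=0$.
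\end{proof}

\begin{Thm}\label{CM}
The sheaf $\cP$ is maximal Cohen--Macaulay on $X\times_BY$, and $e(\cP;x,\lambda)\le0$ for all $(x,\lambda)$.
\end{Thm}
\begin{proof}
By Propositions \ref{hecke} and \ref{untwist}, $\cP_p$ is maximal Cohen--Macaulay on $X_\theta\times_BY$ over a neighbourhood of $0$. By dilation this holds everywhere. As it holds for almost all $p$, it holds over $\C$. The second assertion is \eqref{ineq} with $\epsilon$ torsion.
\end{proof}

\section{Full Faithfulness}\label{S5}

\subsection{Reduction of the de Rham functors}
The stacks $U_\theta$ and $\Loc$ are not proper, so base change needs an argument.

\begin{Lem}\label{bc}
\emph{(i)} Let $N$ be a bounded coherent complex of D-modules on $U_\theta$. In any fixed range of degrees, $\bs^{\dR}N$ commutes with reduction for almost all $p$.

\emph{(ii)} For $\cF\in\Coh(\Loc)$ we have $\ba^{\dR}_p\cF_p=(\ba^{\dR}\cF)_p$ for almost all $p$.
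\end{Lem}
\begin{proof}
(i) By resolving $N$ we may assume $N=I(F)$. Choose a good filtration of $K$ over a chart $S$. By Proposition \ref{hecke} and \eqref{rees}, $\op{gr}K_p$ is supported on $h^{-1}(0)\times S$. The same then holds over $R$. By Lemma \ref{finite}(i), each $H^i(U_\theta,F^\vee\otimes\op{gr}K)$ is finite over $\cO(S_R)$. Hence so is $H^i(U_\theta,F^\vee\otimes K)$, and generic freeness applies.

(ii) Choose an affine immersion $\iota:M\to\mathbb P^d$, and put $\cG=\pi_*\sHom(\cF,K)$. Over $\C$, each
$$R\Gamma(\mathbb P^d,\iota_*\cG(k))=\ba^{\dR}(\cF(-k))$$
is bounded and coherent by Proposition \ref{dR}. By Beilinson's resolution of the diagonal, $\iota_*\cG$ is bounded and coherent over $D_U\boxtimes\cO_{\mathbb P^d}$.

Over $R$, the sum of the sheaves $\mathcal Ext^i(\cF,K)$ is finitely generated over $D_U\boxtimes\cO_{\Loc}$ and the cohomological operators \cite{Gul}. Locally on $M$, the stack $\Loc$ is the quotient of an affine scheme by $\hat G$. After enlarging $R$, this sum therefore has no higher direct images, and its direct image is $R$-free on affine charts. So $\cG_R$ is bounded and coherent over $D_U\boxtimes\cO_M$.

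Coherence over the smaller ring $D_U\boxtimes\cO_{\mathbb P^d}$ is expressed by finitely many equations. On each chart they say that the submodule spanned by a finite generating set is stable under the algebra generators of $\cO_M$. So it also holds over $R$. Then $R\Gamma(\mathbb P^d_R,\iota_*\cG_R)$ is bounded and coherent, and generic freeness applies.
\end{proof}

\subsection{The Dolbeault functors}
Regard $\cP$ as a sheaf on $X_\theta\times Y$, and put
$$\bs_\theta(N)=\op{pr}_{Y*}\sHom(\op{pr}_X^*N,\cP),\qquad \ba_\theta(\cF)=\op{pr}_{X*}\sHom(\op{pr}_Y^*\cF,\cP).$$
By Lemma \ref{finite}(i) and its analogue for $Y$, these complexes are bounded below with coherent cohomology. In each fixed range of degrees they commute with reduction for almost all $p$. They satisfy
\begin{equation}\label{adj}
\RHom(\cF,\bs_\theta N)=\RHom(N\boxtimes\cF,\cP)=\RHom(N,\ba_\theta\cF).
\end{equation}
By Proposition \ref{untwist}, their $(\chi,w)$ components over $\tilde B$ satisfy
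\begin{equation}\label{dict}
\ba^{\dR}_p(\cT\otimes\cF)=\cS\otimes\ba_{\theta,p}\cF,\qquad \bs^{\dR}_p(\cS\otimes N)=\cT\otimes\bs_{\theta,p}N,
\end{equation}
compatibly with the units.

\begin{Prop}\label{ff}
Let $\cF\in\Coh(Y)$. Then $\ba_\theta\cF\in\LL(X_\theta)$. For all large $\theta$, the unit $\cF\to\bs_\theta\ba_\theta\cF$ is an isomorphism.
\end{Prop}
\begin{proof}
We have $(\ba_\theta\cF)_x=\RHom(\cF,\cP_x)$, so the weight bound follows from Theorem \ref{CM}. Boundedness and the assertion about the unit can be checked on classical generators, and for large $\theta$.

Let $Y_0=Y^w$, and let $Y_{i+1}$ be the reduced singular locus of $Y_i$. Let $L$ be an ample determinant bundle on the moduli space of $Y$. Framing at $c_0$ makes $Y$ affine over this space. So every coherent sheaf is a quotient of a sum of bundles $V_{c_0}\otimes L^k$. As $Y_i\setminus Y_{i+1}$ is smooth, induction on $i$ shows that the sheaves
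$$\cF=\cO_{Y_i}\otimes V_{c_0}\otimes L^k$$
generate $\Coh(Y^w)$. They are invariant under dilation.

Define $\Loc_i$ in the same way. The isomorphism of Theorem \ref{NAH} matches $Y_i$ with $\Loc_i$. By Proposition \ref{untwist}(ii), over $\tilde B$ we have $\cT\otimes\cF_p\cong\cF'_p\otimes\pi^*A$. Here $\cF'$ belongs to a finite subset of $\Coh(\Loc)$ independent of $p$ and $\theta$, and $A$ is a line bundle on $M_p\times_B\tilde B$.

This scheme is affine over $\mathbb P^d$. Resolve $A$ by sums of negative powers of $\cO(1)$, truncate, and use Beilinson's resolution. We find that $A$ is a retract of an iterated extension of objects $\cO(l)[i]$ with $0\le l\le d$ and $|i|\le d+1$.

Take $\theta$ so large that Proposition \ref{dR}(ii) holds for the finitely many $\cF'(l)$. Fix an integer $m$. By Lemma \ref{bc} and \eqref{dict}, the following hold over $\tilde B$ for almost all $p$. The complex $\ba_{\theta,p}\cF_p$ lies in a range of degrees independent of $p$ and $m$, and the cone of the unit has no cohomology in degrees $\le m$. (For central characters, the cone lives on $Y^w$.) By dilation both statements hold over all of $B$. They pass to $\C$ in each fixed range of degrees, and $m$ is arbitrary.
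\end{proof}

\begin{Cor}\label{bounded}
\emph{(i)} For $N\in\Coh(X_\theta)$, the complex $\bs_\theta N$ is bounded.

\emph{(ii)} For $N\in\LL(X_\theta)$ and $\theta'\ge\theta$, we have $\bs_{\theta'}j_!N=\bs_\theta N$.
\end{Cor}
\begin{proof}
Let $V$ be a vector bundle on $Y$. For large $\theta'$, the complex $\RHom(\ba_{\theta'}V,\ba_{\theta'}V)=\RHom(V,V)$ is bounded. So $\ba_{\theta'}V$ and its restriction $\ba_\theta V$ have nilpotent singular support. Hence $\RHom(V,\bs_\theta N)$ is bounded for every $V$. Inverting any homogeneous element of $\Lambda_+$ therefore kills $\bs_\theta N$, and (i) follows from Lemma \ref{finite}(ii). Assertion (ii) follows from \eqref{adj}, because $\ba_{\theta'}\cF$ lies in the limit category and restricts to $\ba_\theta\cF$.
\end{proof}

\section{Conservativity}\label{S6}

We show that $\bs_\theta$ kills no nonzero object of the limit category. We add parabolic structures to make a given point stable, and then work on a Deligne--Mumford stack.

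\subsection{Parabolic structures}
Choose $m$ points of $C$ and small regular rational weights at each. Let $f:\Bun_{par}\to\Bun_G$ be the bundle of full flags at these points. Its cotangent stack is a stack of Higgs bundles on a root stack of $C$, that is, of equivariant Higgs bundles on a Galois cover \cite{BS}. So it has HN strata and moduli spaces. The proofs of Lemmas \ref{deep} and \ref{strata} apply to it unchanged.

For generic weights, the semistable locus $X_{par}^{st}$ is a smooth separated Deligne--Mumford stack whose coarse space is projective over its Hitchin base. A power $L$ of the determinant bundle of the cover descends to an ample bundle on the coarse space. It has negative weight on the centre of each unstable stratum.

\begin{Lem}\label{flags}
Given a $G$-bundle $E$, there are points, generic weights and flags making $E$ a stable parabolic bundle.
\end{Lem}
\begin{proof}
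Consider a reduction to a maximal parabolic $Q$, and let $d=\deg(\mathfrak g/\mathfrak q)$. As this bundle is a quotient of $\op{ad}E$, we have $d\ge-k$ and $h^0(\mathfrak g/\mathfrak q)\le d+k$, with $k$ depending only on $E$. So for very general flags, the reduction is in special position at no more than $d+k$ marked points.

A flag in general position adds at least a fixed $\varepsilon>0$ to the parabolic degree of $\mathfrak g/\mathfrak q$. For small weights, a special one adds at least $\varepsilon-1$. The parabolic degree is thus at least $m\varepsilon-k$, which is positive for large $m$.
\end{proof}

\subsection{Vanishing along unstable strata}
Let $\cU\subset\Bun_{par}$ be a deep truncation. We use the earlier notation for a presentation $\cU=Z/H$ and a stratum $\Sigma$ of $T^*\cU$.

\begin{Lem}\label{QR}
Let $N_1,N_2$ be bounded coherent complexes of D-modules on $\cU_p$. Suppose there is $k$ such that, at every $x\in S^0$, the weights of $N_{1,x}$ are at least $-(p-1)\eta-k$ and those of $N_{2,x}$ are less than $(p-1)\eta-k$. Then $R\Gamma_\Sigma\sHom(N_1,N_2)=0$.
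\end{Lem}
\begin{proof}
Let $V\subset T^*Z$ be cut out by the moment equations indexed by the negative weight part $\fh^-$ of $\fh$. It is smooth at $x$, since $\fh_x\subset\mathfrak q$. The fibre $N_{1,x}$ is the derived fibre on $V$ tensored with the Frobenius twist of $\bigwedge\fh^-$. So the fibre on $V$ has weights at least $-(p-1)\eta-k+p\rho$.

The remaining equations are indexed by $\mathfrak q$. By the standard change of rings resolution for a complete intersection, $\sHom(N_1,N_2)$ has a filtration, finite in each degree, with graded pieces
$$\sHom_{D|_V}(N_1,N_2)\otimes\op{Sym}^j(\mathfrak q^*)[-2j].$$
The weights of $\mathfrak q^*$ are $\le0$. Taking homomorphisms over $D_x$, rather than over the ground field, lowers the largest weight by $(p-1)\eta$. So the weights of $\sHom(N_1,N_2)_x$ are less than
$$\big((p-1)\eta-k\big)+\big((p-1)\eta+k-p\rho\big)-(p-1)\eta\le p(\eta-\rho).$$
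Divide by $p$ and apply Lemma \ref{strata}(i).
\end{proof}

\subsection{Shifting the twist}\label{shift}
Let $F$ be a vector bundle on $\cU$ whose fibre at each point of $X^{st}_{par}$ contains every irreducible representation of the stabiliser.

\begin{Lem}\label{complex}
For every $\ell$ there are integers $0<k_1<\dots<k_\ell$ with the following property. For almost all $p$ and \emph{every} integer $j$, there is a complex of D-modules on $\cU_p$
$$E_\ell\to\dots\to E_1\to I(F\otimes L^j)\to0,$$
with $E_i$ a finite sum of copies of $I(F\otimes L^{j-k_i})$, which is exact on $X_{par}^{st}$ except at $E_\ell$.
\end{Lem}
\begin{proof}
Work first over $\C[\kappa]$, with the twisted differential operators $L^{-\kappa}DL^\kappa$ filtered by order. Let $N$ be a coherent module with a good filtration. Then $\op{gr}N$ is a coherent sheaf on $T^*\cU\times\mathbb A^1$.

For large $k$, Lemma \ref{strata}(i) shows that the cohomology of $\op{gr}N\otimes F^\vee\otimes L^k$ can be computed on the stable locus. So its higher cohomology vanishes by Serre's theorem, and its sections lift to $N$. We obtain a filtered map to $N$, from a finite sum of copies of $I(F\otimes L^{-k})$ with shifted filtrations, whose symbol is surjective on the stable locus. On this locus, the associated graded of the kernel is the kernel of the symbol.

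Start with $N=I(F)$ and iterate. The resulting symbol complex on $X^{st}_{par}\times\mathbb A^1$ is a complex of vector bundles which is exact except at its left end. It is locally split, so it remains exact for almost all $p$ and all values of $\kappa$. Put $\kappa=j$ and tensor with $L^j$.

The cohomology modules in question have characteristic varieties disjoint from $X^{st}_{par}$. Every point of $X^{st}_{par}$ has a limit in $X^{st}_{par}$ under dilation, by properness of the Hitchin map. By \eqref{rees}, the supports are also disjoint from $X^{st}_{par}$.
\end{proof}

\begin{Prop}\label{cons}
If $N\in\LL(X_\theta)$ and $\bs_\theta N=0$, then $N=0$.
\end{Prop}
\begin{proof}
Suppose $N\ne0$. We may assume that $N$ lives on $X^\chi$ and has central character $w$. After tensoring with a Koszul complex, we may assume it is supported over one point of $B$. Choose $(E,\varphi)$ in its support and apply Lemma \ref{flags} to $E$. This gives a point $x\in X_{par}^{st}$ whose underlying parabolic bundle has finite automorphism group.

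Choose $\theta\le\theta'\le\theta''$ and a deep truncation $\cU$ such that
$$X^{st}_{par}\subset T^*f^{-1}U_{\theta'},\qquad f^{-1}U_{\theta'}\subset\cU\subset f^{-1}U_{\theta''}.$$
Extend $N$ to $X_{\theta''}$ by $j_!$. Then $\bs_{\theta'}N=0$ by Corollary \ref{bounded}. Reduce modulo $p$ and dilate, so that $N_p$ lifts to an accessible point of $\tilde B$. Then $\tilde N=\cS^{\chi,w}\otimes N_p$ is a complex of D-modules on $U_{\theta'',p}$. Put
$$\mathsf H(j)=\RHom_{X^{st}_{par}}\big(f^*\tilde N,I(F\otimes L^j)\big).$$
The stack $X^{st}_{par}$ is smooth and tame. So there is $a$, independent of $p$, such that $\RHom$ from $f^*\tilde N$ to any twisted vector bundle on it lies in degrees $[-a,a]$. The modules $I(F\otimes L^j)$ are maximal Cohen--Macaulay, hence are such bundles.

\emph{Step 1: if $P\in\Dmod(U_{\theta'})$ is compact, then $\RHom(\tilde N,P_p)$ vanishes in any fixed range of degrees for almost all $p$.}
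By Proposition \ref{dR}(iii) and Lemma \ref{bc}(ii), we have $P_p=\ba_p^{\dR}\cF_p$ for some $\cF$. So it suffices to prove the same vanishing for $\bs_p^{\dR}\tilde N$. On $\Loc_p^w$ it follows from \eqref{dict}.

For each $w'$, the centre $Z(G)$ acts on $K_p$ over $X^\chi\times_B\Loc_p^{w'}$ by a single character. Every character arises in this way, since every character occurs on some $P_p$. By counting, distinct $w'$ give distinct characters. So $\bs_p^{\dR}\tilde N$ vanishes on the other components.

\emph{Step 2: there is $j_0$ such that, for each fixed $j\ge j_0$, we have $\mathsf H(j)=0$ for almost all $p$.}
Since $N$ lies in the limit category, \eqref{top} and Lemma \ref{centre} show that the weights of the fibres of $\tilde N$ are at least $-(p-1)\eta-O(1)$. We need this only for the finitely many cocharacters of the strata of $T^*\cU$. The same bound holds for $f^*\tilde N$, with the new $\eta$. Indeed, it is \'etale locally $\tilde N\boxtimes\cO$, and $\cO$ has its Spencer resolution.

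On the centres of unstable strata, the weights of $I(F\otimes L^j)$ are at most $(p-1)\eta+O(1)-j$. By Lemma \ref{QR}, for $j\ge j_0$ the restriction map
$$\RHom_{\cU}\big(f^*\tilde N,I(F\otimes L^j)\big)\longrightarrow\mathsf H(j)$$
is an isomorphism. It factors through $\RHom$ on $f^{-1}U_{\theta'}$. As $f$ is smooth and projective, the latter is a shift of $\RHom_{U_{\theta'}}(\tilde N,P_p)$ with $P=f_*I(F\otimes L^j)$. This $P$ is induced from a perfect complex, so it is compact. By Step 1, $\mathsf H(j)$ vanishes in degrees $[-a,a]$, hence entirely.

\emph{Step 3.} Apply Lemma \ref{complex} with $\ell>2a$. Fix $p$ such that this lemma holds and $\mathsf H(j)=0$ for $j_0\le j\le j_0+k_\ell$. On $X^{st}_{par}$, the kernel at $E_\ell$ is a twisted vector bundle. So if all $\mathsf H(j-k_i)$ vanish, then $\mathsf H(j)$ lies in degrees $\le a-\ell<-a$ and also vanishes. By induction, $\mathsf H(j)=0$ for all $j\ge j_0$.

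Now $L^p$ is the Frobenius pullback of $L$. Therefore
$$\mathsf H(pj)=R\Gamma\big(X_{par}^{st},\sHom(f^*\tilde N,I(F))\otimes L^j\big).$$
By ampleness, $\sHom(f^*\tilde N,I(F))$ has zero direct image on the coarse space. But a dilate of $x_p$ lies in the support of $f^*\tilde N$. At that point $\cU$ is Deligne--Mumford, and the fibre of $I(F)$ is the fibre of $I(\cO)$ tensored with that of $F$. By the choice of $F$, the top cohomology of the fibre of $\sHom(f^*\tilde N,I(F))$ has nonzero invariants under the stabiliser. This is a contradiction.
\end{proof}

\section{The Equivalence and its Consequences}\label{S7}

\subsection{The Dolbeault equivalence}
Let $\ba\cF$ be the compatible system $(\ba_\theta\cF)_\theta$, and put $\Phi(\cF)=\ba(\sHom(\cF,\cO_Y))$. On perfect complexes this is the integral functor with kernel $\cP$.

\begin{Thm}\label{main}
$\Phi$ is an $\cO(B)$-linear equivalence $\Coh(Y)\simeq\LL(X)$. It induces \eqref{conj} and matches the objects with nilpotent singular support.
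\end{Thm}
\begin{proof}
Since $Y$ is Gorenstein, it suffices to show that $\ba$ is an anti-equivalence. Let $\theta$ be large for $\cF$, and let $\theta'\ge\theta$. By Proposition \ref{ff} and Corollary \ref{bounded}(ii), the counit $j_!\ba_\theta\cF\to\ba_{\theta'}\cF$ becomes an isomorphism under $\bs_{\theta'}$. It is an isomorphism by Proposition \ref{cons}. So $\ba\cF=j_!\ba_\theta\cF$ lies in $\LL(X)$. Moreover,
$$\RHom(\ba\cF,\ba\cG)=\RHom(\ba_\theta\cF,\ba_\theta\cG)=\RHom(\cG,\bs_\theta\ba_\theta\cF)=\RHom(\cG,\cF).$$

Let $N\in\LL(X_\theta)$. By Corollary \ref{bounded}, $\cF=\bs_\theta N=\bs_{\theta'}j_!N$ lies in $\Coh(Y)$. Consider the unit $j_!N\to\ba_{\theta'}\cF$. Its image under $\bs_{\theta'}$ is left inverse to the unit of $\cF$, which is invertible for large $\theta'$. By Proposition \ref{cons}, $j_!N\cong\ba\cF$. So $\ba$ is essentially surjective.

The central characters of $\cP$ give \eqref{conj}. By Lemma \ref{finite}(iii), on both sides nilpotent singular support is equivalent to boundedness of the endomorphism complex.
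\end{proof}

\subsection{Quasi-BPS categories}
\begin{Thm}\label{bps}
The restriction of $\cP$ to $X^{ss}\times_BY$ defines an equivalence $\LL(Y^w)_{-\chi}\simeq\LL(X^{\chi,ss})_w$.
\end{Thm}
\begin{proof}
Let $\bs_0$ and $\ba_0$ be the functors defined by the restricted kernel. As in Corollary \ref{bounded}(ii), on $\LL(X^{ss})$ we have $\bs_0=\ba^{-1}j_!$. So $\bs_0$ is fully faithful on this category. It takes values in $\LL(Y)$, by Theorem \ref{CM} for $\hat G$. Exchanging the groups, $\ba_0$ is a fully faithful contravariant functor from $\LL(Y)$ to $\LL(X^{ss})$. The two functors are adjoint as in \eqref{adj}. So both units are isomorphisms, and the functors are mutually inverse. Finally, duality preserves $\LL(Y)$ because the weight interval is symmetric.
\end{proof}

\subsection{Translation operators and eigensheaves}
Let $y\in Y$ be polystable, lying over any $b\in B$. For an irreducible representation $\xi$ of $\op{Aut}(y)$, let $\mathbf A_y(\xi)$ be the image under $\Phi$ of the corresponding skyscraper sheaf. It is supported on $X_b$. For a local section $t$ of $\fP$ near $b$, let $\chi_t$ be the character by which $\op{Aut}(y)$ acts on the fibre of $\cL_t$.

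\begin{Cor}\label{frac}
The objects $\mathbf A_y(\xi)$ have only scalar endomorphisms and are pairwise non-isomorphic. They satisfy
$$t^*\mathbf A_y(\xi)\cong\mathbf A_y(\xi\otimes\chi_t).$$
\end{Cor}
\begin{proof}
The first assertion follows from Theorem \ref{main}. By \eqref{transl}, we have $t^*\Phi(\cF)\cong\Phi(\cF\otimes\cL_t)$ near $b$, which gives the second.
\end{proof}

For $G=\op{SL}_n$ and $b$ elliptic, an eigenproperty of this form is the main theorem of \cite{RS}.

\end{document}
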